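# A spectral gap for damped waves and the half-entropy bound in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Nonnenmacher's conjecture on the damped wave equation. On an Anosov manifold of any dimension, negative pressure of the undamped set implies a spectral gap and exponential energy decay for regular data, however weak the damping. We give a variational lower bound for the high-frequency gap, valid also in nonpositive curvature. The same method proves the Anantharaman–Nonnenmacher entropy conjecture in every dimension, and its analogue on compact locally symmetric spaces of any rank.

## 1. Results

Let $M$ be a closed connected smooth Riemannian manifold of dimension $d\ge2$, with geodesic flow $g^t$ on $S^*M$. Let $\mathcal M$ be the set of invariant probability measures. For $\mu\in\mathcal M$, write $h_{KS}(\mu)$ for its entropy and $\chi(\mu)$ for the $\mu$-integral of the sum of the positive Lyapunov exponents. Our geometric hypothesis is:

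**(J)** There is $C_0\geq 1$ such that every Jacobi field with $J(0)=0$ along a unit-speed geodesic satisfies $|J(s)|\le C_0|J(t)|$ for $0\le s\le t$.

This holds if the geodesic flow is Anosov or the curvature is nonpositive (Lemma 1).

### 1.1. Damped waves

Let $a\in C^\infty(M)$, $a\ge0$, $a\not\equiv0$, and consider
$$(\partial_t^2-\Delta+2a\partial_t)v=0.\tag{1}$$
The eigenfrequencies are the $\tau\in\mathbb C$ for which $\mathcal P(\tau)=-\Delta-2ia\tau-\tau^2$ is not invertible. Let $\mathcal N\subset S^*M$ be the union of the orbits on which $a$ vanishes identically. The *pressure condition*, vacuous if $\mathcal N=\emptyset$, is
$$\max\{h_{KS}(\mu)-\tfrac12\chi(\mu):\ \mu\in\mathcal M,\ \mu(\mathcal N)=1\}<0.\tag{P}$$
Nonnenmacher [N1] conjectured that, on an Anosov manifold, (P) implies $\operatorname{Im}\tau\le-c<0$ for all eigenfrequencies $\tau\ne0$. See also the appendix of [R4]. To my knowledge, the best previous results are the following.

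- Lebeau [L] and Sjöstrand [Sj] obtained the high-frequency gap $\min_\mu\int a\,d\mu$. It vanishes when $\mathcal N\neq\emptyset$.
- Schenck [S1] obtained, in negative curvature, the gap $\min_\mu\{\int a\,d\mu+\frac12\chi(\mu)-h_{KS}(\mu)\}$ when this is positive. Under (P), this settles the problem once $a$ is multiplied by a large constant [S2].
- Nonnenmacher [N1] gave a gap under a more restrictive condition involving the maximal expansion rate $\lambda_{\max}$. That condition reduces to (P) in constant curvature.
- Under (P), Rivière [R3] and Nonnenmacher–Rivière [R4] obtained a strip of shrinking width $c/\log|\tau|$.
- On hyperbolic and Anosov *surfaces*, Jin [Ji] and Dyatlov–Jin–Nonnenmacher [DJN] obtained a gap without (P).

Write $x_+=\max(x,0)$ and define
$$\gamma(a)=\min_{\mu\in\mathcal M}\Big\{\int a\,d\mu+\big(\tfrac12\chi(\mu)-h_{KS}(\mu)\big)_+\Big\}.$$
This is at least as large as both explicit gaps above.

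**Theorem A.** *Assume (J).*

*(i) For every $\varepsilon>0$ there is $C$ such that*
$$\|\mathcal P(\tau)^{-1}\|_{L^2\to L^2}\le C|\tau|^{2d}\quad\text{if }\ |\operatorname{Re}\tau|\ge C,\ \ -\gamma(a)+\varepsilon\le\operatorname{Im}\tau\le1 .$$

*(ii) One has $\gamma(a)>0$ if and only if (P) holds. In that case all nonzero eigenfrequencies satisfy $\operatorname{Im}\tau\le-c<0$. Moreover, for each $s>0$ there are $C_s,c_s>0$ such that solutions of (1) satisfy, for $t\geq0$,*
$$\|\nabla v(t)\|_{L^2}+\|\partial_tv(t)\|_{L^2}\le C_se^{-c_st}\|(v(0),\partial_tv(0))\|_{H^{1+s}\times H^s}.$$

### 1.2. Entropy of semiclassical measures

A sequence of unit vectors $u_h\in L^2(M)$, $h\to0$, has *semiclassical measure* $\mu$ if $\langle \mathrm{Op}_h(q)u_h,u_h\rangle\to\int q\,d\mu$ for all $q\in C_c^\infty(T^*M)$.

For eigenfunctions on Anosov manifolds, Anantharaman [A] proved $h_{KS}(\mu)>0$. The bound $h_{KS}(\mu)\ge\frac12\chi(\mu)$ was conjectured in [A, AN]. It was proved in constant curvature in [AN], and for Anosov and nonpositively curved surfaces by Rivière [R1, R2].

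For general Anosov manifolds, Anantharaman–Koch–Nonnenmacher [AKN] proved $h_{KS}(\mu)\ge\chi(\mu)-\frac{d-1}2\lambda_{\max}$, whose right side can be negative. Rivière [R3] showed that some ergodic components nearly satisfy the conjectured bound. See [N2] for a recent survey.

**Theorem B.** *Assume (J). Let $\|u_h\|=1$ and $\|(h^2\Delta+1)u_h\|=o(h/|\log h|)$. Every semiclassical measure $\mu$ of $(u_h)$ satisfies*
$$h_{KS}(\mu)\ge\tfrac12\chi(\mu).$$

For example, take a complex hyperbolic manifold of complex dimension $n$ with curvature in $[-4,-1]$. The bound of [AKN] is $1$, and Theorem B gives $n$.

Now let $G$ be a connected noncompact semisimple Lie group with finite centre, $K$ a maximal compact subgroup, and $\Gamma$ a torsion-free cocompact lattice. Let $\mathfrak a$ be a Cartan subspace and $Z$ its centralizer in $K$. Denote the restricted roots by $\alpha$ and their multiplicities by $m_\alpha$.

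Consider normalized joint eigenfunctions of the invariant differential operators on $M=\Gamma\backslash G/K$. Assume their spectral parameters $\nu\in\mathfrak a^*$ satisfy $h=|\nu|^{-1}\to0$ and $h\nu\to\Lambda$, with $\Lambda$ regular. In a regular limit direction the parameters are automatically real for small $h$. The semiclassical measures live on $\Gamma\backslash G\cdot(o,\Lambda)\simeq\Gamma\backslash G/Z$, where $o=eK$, and are invariant under right translation by $\exp\mathfrak a$. For these facts see [SV] and [AS, §1.3].

**Theorem C.** *For every such measure $\mu$ and every $Y\in\mathfrak a$,*
$$h_{KS}(\mu,e^Y)\ge\tfrac12\sum_\alpha m_\alpha\,\alpha(Y)_+ .$$

This is the conjecture stated by Anantharaman and Silberman [AS, §1.4]. They proved the lower bound $\sum_\alpha m_\alpha\big(\alpha(Y)-\frac12\max_\beta\beta(Y)\big)_+$.

### 1.3. The method

Our method has a point in common with Rivière's proof for surfaces [R1]. The entropic uncertainty principle [MU] interpolates between unitarity and a dispersive bound. Rivière applies it so that each orbit is charged with *its own* Birkhoff sum of the logarithmic unstable Jacobian, instead of with $\lambda_{\max}$. He stops each orbit when this sum reaches about $|\log h|$. Egorov's theorem must hold up to the stopping time, which requires isotropic expansion.

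Our accounting is also orbit-by-orbit, but uses an exponential weight rather than a stopping time. With $P=-h^2\Delta/2$ and $Q=\mathrm{Op}_h(q)$, the operator
$$W_z(t)=\exp\big(t(-iP/h+zQ)\big)\tag{2}$$
weights each orbit by $\exp(z\int_0^t q\circ g^s\,ds)$. For $\operatorname{Re}z=0$ it is unitary. For $\operatorname{Re}z=1$ it obeys a pressure bound at any logarithmic time. We interpolate in $z$, following Stein [St].

Intermediate values of $z$ give Theorem A. The derivative at $z=0$ gives Theorems B and C. No long-time Egorov theorem is needed.

The pressure bound is of the type developed in [A, AN, NZ, S1]. We prove the version we need, working on the universal cover as in Bérard [B].

## 2. Dynamics and Jacobi fields

For a $C^\infty$ flow $g^t$ on a compact manifold, $h_{KS}$ is bounded, affine and upper semicontinuous on the compact convex set of invariant probability measures [W, Ne]. For continuous $f$, put
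$$\Pr(f)=\max_\mu\Big(h_{KS}(\mu)+\int f\,d\mu\Big).$$
A set $\Sigma$ is $(t,\delta)$-separated if any two of its points have images at distance at least $\delta$ at some time in $[0,t]$. By the variational principle [W, Ch. 9], for $\delta,\varepsilon>0$ there is $C$ such that
$$\sum_{\rho\in\Sigma}\exp\int_0^tf(g^s\rho)\,ds\le Ce^{t(\Pr(f)+\varepsilon)}\tag{3}$$
for all $t\ge0$ and all such $\Sigma$. Since entropy is concave and upper semicontinuous, Fenchel–Moreau duality gives
$$h_{KS}(\mu)=\inf_{f\in C^0}\Big(\Pr(f)-\int f\,d\mu\Big).\tag{4}$$

**Lemma 1.** *Nonpositively curved manifolds and Anosov manifolds satisfy (J).*

*Proof* (cf. [E]). In nonpositive curvature $|J|$ is convex, so $C_0=1$ works.

In the Anosov case there are no conjugate points, and the stable and unstable bundles meet the vertical bundle trivially [K, E]. Hence stable and unstable Jacobi fields satisfy $|\dot J|\le C|J|$.

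It suffices to treat a perpendicular field $J$ with $J(0)=0$. Write $J=J^+-J^-$ with $J^+$ unstable and $J^-$ stable, so that $J^+(0)=J^-(0)$. For $0\le s\le t$,
$$|J^+(s)|\le C|J^+(t)|,\qquad |J^-(s)|\le C|J^+(0)|\le C'e^{-ct}|J^+(t)|.$$
Thus $|J(s)|\le C''|J^+(t)|\le 2C''|J(t)|$ once $t$ exceeds a uniform $t_0$. For $t\le t_0$, compactness and the absence of conjugate points give $|J(t)|\asymp t|\dot J(0)|$. ∎

Condition (J) excludes conjugate points. For $\rho\in S^*M$ and $r>0$, let $A_r(t)$ be the perpendicular Jacobi tensor along the geodesic of $\rho$ with $A_r(-r)=0$ and $A_r(0)=I$. Then $U_r(\rho)=\dot A_r(0)$ is the shape operator of the sphere of radius $r$ in the universal cover with outward normal $\rho$.

**Lemma 2.** *Under (J) there is a continuous field $U$ with $\|U_r-U\|\le C_0^2/r$. The function $\varphi=\operatorname{tr}U$ satisfies $\int\varphi\,d\mu=\chi(\mu)$ for all $\mu\in\mathcal M$.*

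*Proof.* For $r<R$, reduction of order gives
$$A_r(t)=A_R(t)\Big(\int_{-r}^t(A_R^*A_R)^{-1}ds\Big)N^{-1},\qquad N=\int_{-r}^0(A_R^*A_R)^{-1}ds .$$
Hence $U_r=U_R+N^{-1}$. By (J), $\|A_R(s)\|\le C_0$ on $[-R,0]$, so $N\ge rC_0^{-2}$. This proves the first assertion.

As a uniform limit, $U$ is symmetric and solves the Riccati equation along orbits. Its graph is therefore an invariant Lagrangian subbundle of the symplectic bundle of perpendicular Jacobi data.

The Jacobi fields in this subbundle are limits of fields $A_r(t)v$, so they are bounded for $t\le0$. Its Lyapunov exponents are therefore nonnegative. By symplectic duality, the exponents of the quotient bundle are their negatives. So the sum of the positive exponents is the growth rate of the determinant on the graph of $U$. That rate is the Birkhoff average of $\operatorname{tr}U$. ∎

## 3. Interpolation

**Lemma 3.** *Let $P$ be self-adjoint, $Q$ bounded and self-adjoint, and $\Pi$ an orthogonal projection. Define $W_z(t)$ by (2). Let $t,\ell\ge0$, $p\in\mathbb R$, $\eta>0$, and $R\ge1+\sqrt{(\|Q\|+|p|)/\eta}$. Suppose that*
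$$\|W_{1+iy}(t)\Pi\|\le e^{\ell+tp}\quad\text{for }|y|\le R.$$
*Then, for $0\le\theta\le1$ and $|y|\le1$,*
$$\|W_{\theta+iy}(t)\Pi\|\le e^{\theta(\ell+tp+t\eta)}.\tag{5}$$
*Moreover, every unit vector $u$ in the range of $\Pi$ satisfies*
$$\int_0^t\langle Qe^{-isP/h}u,e^{-isP/h}u\rangle\,ds\le\ell+tp+t\eta.\tag{6}$$

*Proof.* The Dyson series shows that $W_z(t)$ is entire in $z$. Since $-iP/h+i(\operatorname{Im}z)Q$ is skew-adjoint,
$$\|W_z(t)\|\le e^{t|\operatorname{Re}z|\|Q\|}.\tag{7}$$
Fix $|y|\le1$ and put $\mathcal F(z)=e^{t\eta(z-iy)^2}W_z(t)\Pi$. This function is bounded on the strip $0\le\operatorname{Re}z\le1$.

On $\operatorname{Re}z=0$ its norm is at most $1$. On $\operatorname{Re}z=1$ its norm is at most $e^{\ell+tp+t\eta}$: use the hypothesis when $|\operatorname{Im}z|\le R$, and (7) with the choice of $R$ otherwise. The three-lines theorem at $z=\theta+iy$ gives (5).

By Duhamel's formula,
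$$\langle W_\theta(t)u,W_0(t)u\rangle=1+\theta\int_0^t\langle Qe^{-isP/h}u,e^{-isP/h}u\rangle\,ds+O(\theta^2).$$
Comparing with (5) as $\theta\downarrow0$, with $h$ and $t$ fixed, gives (6). ∎

## 4. Weighted propagation of one WKB state

Let $\pi:X\to M$ be the universal cover. For compactly supported $u$ on $X$, let $\pi_*u$ be the sum of its deck translates, viewed on $M$. Put $\delta=\frac12\operatorname{inj}(M)$ and $L=|\log h|$. Let $r_0>0$ be a small constant depending only on $M$, fixed in §5.

**The operator $Q$.** From now on, $Q$ is a symmetric operator that is a finite sum of operators
$$u\mapsto(2\pi h)^{-d}\iint e^{i(x-x')\cdot\xi/h}c(x,x',\xi)u(x')\,dx'd\xi .$$
Each term is written in a coordinate ball of diameter less than $r_0$. Each $c$ is a symbol of order zero, compactly supported in $(x,x')$. The real principal symbol of $Q$ is denoted by $q$.

Every real $q\in C_c^\infty(T^*M)$ has such a quantization. Multiplication by a real smooth function is also of this form. The operator $Q$ is bounded uniformly in $h$, and its lift to $X$ satisfies $\pi_*Q=Q\pi_*$.

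**The data.** Fix $\kappa,R>0$. The objects below may depend on $h$ and on other parameters, and all bounds are uniform in these. Call a tensor *tame* if, for each $k\geq0$, its $k$-th spatial covariant derivative is $O(L^{C_k})$.

Let $P$ be a self-adjoint differential operator on $M$, and let $E\in\mathbb R$. Let $S$ be a real function and $V$ a real vector field on an open set $\Omega\subset X$. Let $B\subset\Omega$ be compact, of diameter less than $\delta$. We assume:

- **(W1)** The flow $F_t:\Omega\to\Omega$ of $V$ exists for $t\ge0$, and $|dF_t\,v|\ge c|v|$ for a fixed $c>0$.
- **(W2)** The open $r_0$-neighbourhood of $\bigcup_{0\le t\le\kappa L}F_t(B)$ lies in $\Omega$. On it, $dS$, $V$ and $\operatorname{div}V$ are bounded and tame.
- **(W3)** On that neighbourhood,
$$e^{-iS/h}(P-E)e^{iS/h}=-ih\big(V+\tfrac12\operatorname{div}V\big)+h^2D,$$
where $D$ is a differential operator of fixed order with tame coefficients.

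**Proposition 4.** *Let $b$ be supported in $B$ and bounded in $C^\infty$. Fix $m$. For $0\le t\le\kappa L$ there is a finite set $\Sigma\subset B$ such that, for $\operatorname{Re}z=1$, $|\operatorname{Im}z|\le R$ and small $h$,*
$$\|W_z(t)\pi_*(e^{iS/h}b)\|_{L^2}\le h^{-d}L^C\sum_{x\in\Sigma}\exp\int_0^t\big(q(\cdot,dS)-\tfrac12\operatorname{div}V\big)(F_sx)\,ds+O(h^m).$$
*For any distinct $x,x'\in\Sigma$ there is $s\in[0,t]$ with $\operatorname{dist}_M(\pi F_sx,\pi F_sx')=\delta$.*

*Proof.* **Step 1: transport preserves tameness.** For a time-dependent covariant $k$-tensor $T$, we have $\partial_sF_s^*T=F_s^*(\partial_s+\mathcal L_V)T$. Integrate this identity and evaluate on vectors whose images under $dF_t$ have length one. By (W1), their images under $dF_s$ have length at most $c^{-1}$ for $s\le t$. Thus
$$|T(t,F_tx)|\le c^{-k}\Big(|T(0,x)|+\int_0^t|(\partial_s+\mathcal L_V)T|(s,F_sx)\,ds\Big).\tag{8}$$
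The commutator $[\mathcal L_V,\nabla]$ has order zero. Its coefficients are contractions of $\nabla^2V$ and of the curvature tensor with $V$. So, for a function $f$,
$$(\partial_t+\mathcal L_V)\nabla^kf=\nabla^k(\partial_t+V)f+\sum_{j<k}T_{k,j}*\nabla^jf,$$
where the $T_{k,j}$ are tame and $*$ denotes contraction. By (8) and induction on $k$, if $f(0)$ is tame on $B$ and $(\partial_t+V)f$ is tame on $F_t(B)$, then $f$ is tame on $F_t(B)$ for $t\le\kappa L$.

**Step 2: conjugating $Q$.** In a coordinate ball write $S(x)-S(x')=(x-x')\cdot\Phi(x,x')$, where $\Phi=\int_0^1dS(x'+s(x-x'))\,ds$. The corresponding term of $e^{-iS/h}Q(e^{iS/h}f)$ is
$$(2\pi h)^{-d}\iint e^{i(x-x')\cdot\xi/h}c\big(x,x',\xi+\Phi(x,x')\big)f(x')\,dx'd\xi .$$
The phase is quadratic, so stationary phase [Z, Ch. 4] gives an expansion in powers of $h$. The remainder after $n$ terms is bounded by $h^n$ times finitely many derivatives of the amplitude. The derivatives of $c(x,x',\xi+\Phi)$ are bounded by powers of $L$.

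Together with (W3), this gives, for $f(t)$ supported in $F_t(B)$,
$$\begin{aligned}&e^{-i(S-tE)/h}(\partial_t+iP/h-zQ)\big(e^{i(S-tE)/h}f\big)\\&\quad=\big(\partial_t+V+\tfrac12\operatorname{div}V-zq(\cdot,dS)\big)f+\sum_{j=1}^{n-1}h^jD_jf+O\big(h^nL^{C_n}\|f\|_{C^{k_n}}\big).\end{aligned}\tag{9}$$
The $D_j$ are differential operators with tame coefficients. The remainder is measured in $L^\infty$ and is supported within distance $r_0$ of $F_t(B)$.

**Step 3: an approximate solution.** Define $w$ by
$$w(t,F_tx)=\int_0^t\big(zq(\cdot,dS)-\tfrac12\operatorname{div}V\big)(F_sx)\,ds .$$
It is tame by Step 1, and $|w|\le Ct$. The operators $e^{-w}D_je^w$ therefore have tame coefficients. Solve successively
$$(\partial_t+V)b_k=-\sum_{j=1}^ke^{-w}D_j(e^wb_{k-j}),\qquad 0\le k<n,$$
with $b_0(0)=b$ and $b_k(0)=0$ for $k\geq1$. Each $b_k(t)$ is supported in $F_t(B)$ and is tame by Step 1. Set
$$u(t)=e^{i(S-tE)/h}e^w\sum_{k<n}h^kb_k .$$
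By (9), $(\partial_t+iP/h-zQ)u=O(h^nL^{C_n}e^{Ct})$, with $C$ independent of $n$. This error is supported in a ball of radius $O(1+t)$. Such a ball contains $O(e^{Ct})$ points of each fibre of $\pi$. Duhamel's formula and (7) give
$$\|W_z(t)\pi_*u(0)-\pi_*u(t)\|_{L^2}=O(h^{n-C\kappa}L^{C_n}),$$
with $C$ still independent of $n$. Choose $n$ so that this is $O(h^m)$.

**Step 4: summing over the sheets.** The Sobolev embedding $W^{d,1}(M)\subset L^2(M)$ gives
$$\|\pi_*u(t)\|_{L^2(M)}\le C\sum_{k\le d}\|\nabla^ku(t)\|_{L^1(X)}\le h^{-d}L^C\int_{F_t(B)}e^{\operatorname{Re}w}.$$
Choose $x_1,x_2,\ldots\in B$ greedily: $x_j$ maximizes $\operatorname{Re}w(t,F_tx)$ among the points with $\operatorname{dist}_X(F_tx,F_tx_i)\ge\delta$ for all $i<j$. By compactness this produces a finite set $\Sigma$.

Every point of $F_t(B)$ is at distance less than $\delta$ from some $F_tx_j$. For the first such $j$, the value of $\operatorname{Re}w$ at that point is at most its value at $F_tx_j$. Hence
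$$\int_{F_t(B)}e^{\operatorname{Re}w}\le C\sum_{x\in\Sigma}e^{\operatorname{Re}w(t,F_tx)}.$$
This proves the estimate.

Finally, for distinct $x,x'\in\Sigma$, the distance in $X$ between $F_sx$ and $F_sx'$ is less than $\delta$ at $s=0$ and at least $\delta$ at $s=t$. At some time it equals $\delta<\operatorname{inj}(M)$, and it is then also the distance in $M$. ∎

## 5. The main estimate

In §§5–7, $P=-h^2\Delta/2$, and $\Pi_h$ is the spectral projection onto $|h\sqrt{-\Delta}-1|\le h^{1/2}$.

**Theorem D.** *Assume (J), and fix $Q$ and $\kappa>0$. For small $h$, all $0\le t\le\kappa L$, $0\le\theta\le1$ and $|y|\le1$,*
$$\|W_{\theta+iy}(t)\Pi_h\|\le\Big(h^{-2d-1}e^{t\Pr(q-\varphi/2)}\Big)^\theta.\tag{10}$$
*Moreover, every unit vector $u$ in the range of $\Pi_h$ satisfies*
$$\int_0^t\langle Qe^{-isP/h}u,e^{-isP/h}u\rangle\,ds\le(2d+1)L+t\Pr(q-\varphi/2).\tag{11}$$

*Proof.* Put $p=\Pr(q-\varphi/2)$. By Lemma 3 with $\ell=2dL$ and $\eta=1/\kappa$, it suffices to prove that, for each fixed $R$ and small $h$,
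$$\|W_{1+iy}(t)\Pi_h\|\le h^{-2d}e^{tp}\qquad(|y|\le R,\ 0\le t\le\kappa L).\tag{12}$$

**Decomposition into spherical waves.** We use Sogge's reproducing formula ([So, §5.1]; see also [BGT, §2]). There is $r_0>0$ such that, for any $m$, every normalized eigenfunction with $-\Delta\psi=\lambda^2\psi$, $\lambda\ge1$, satisfies
$$\psi=\lambda^{\frac{d-1}2}\int_Me^{i\lambda\operatorname{dist}(\cdot,x_0)}b_\lambda(\cdot,x_0)\psi(x_0)\,dx_0+O_{L^2}(\lambda^{-m}).\tag{13}$$
Here $b_\lambda$ is bounded in $C^\infty$ and supported where $2r_0\le\operatorname{dist}\le\delta/3$. The formula comes from the short-time wave parametrix applied to $\vartheta(\sqrt{-\Delta}-\lambda)$, where $\vartheta(0)=1$ and $\hat\vartheta$ is supported in a short interval near, but not containing, $0$.

Let $\lambda=\sigma/h$ with $|\sigma-1|\le h^{1/2}$. Let $r$ be the distance in $X$ from a lift of $x_0$. It is smooth where it is positive, since there are no conjugate points. Take
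$$\Omega=\{r>r_0\},\quad B=\{2r_0\le r\le\delta/3\},\quad S=\sigma r,\quad V=\sigma\nabla r,\quad E=\sigma^2/2 .$$

**Verification of (W1)–(W3).** Condition (W3) holds with $D=-\Delta/2$. The map $dF_t$ preserves the radial unit vector. It sends $J(s)$ to $J(s+\sigma t)$ for perpendicular Jacobi fields vanishing at the centre. So (J) gives (W1).

For (W2), Lemma 2 shows that $\nabla^2r$ is bounded on $\{r\ge r_0\}$. For $k\ge3$, differentiate $\frac12|\nabla r|^2=\frac12$ covariantly $k$ times. After reordering derivatives, the terms containing at least $k$ derivatives of $r$ in one factor are
$$(\nabla_{\nabla r}\nabla^kr)(e_1,\dots,e_k)+\sum_i\nabla^kr(e_1,\dots,\nabla_{e_i}\nabla r,\dots,e_k)=(\mathcal L_{\nabla r}\nabla^kr)(e_1,\dots,e_k).$$
All other terms, including those produced by reordering, are polynomials in $\nabla^jr$, $1\le j<k$, and in the curvature tensor and its derivatives.

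Inequality (8) uses only (W1). Applying it from the sphere $r=r_0$, we get by induction
$$|\nabla^kr|\le C_k(1+r)^{C_k}\qquad(r\ge r_0).$$
Since $r=O(L)$ in the relevant region, (W2) follows.

**The pressure bound.** For $x\in B$, let $\rho_x\in S^*M$ be the projection of $(x,dr)$. Then
$$\operatorname{div}V(F_sx)=\sigma\operatorname{tr}U_{r(x)+\sigma s}(g^{\sigma s}\rho_x).$$
By Lemma 2 and $|\sigma-1|\le h^{1/2}$, the exponent in Proposition 4 equals
$$\int_0^{\sigma t}(q-\varphi/2)(g^s\rho_x)\,ds+O(\log L).$$
The points $\rho_x$, $x\in\Sigma$, are $(\sigma t,\delta)$-separated in the Sasaki metric. Combining Proposition 4 with (3) and (13), we obtain
$$\|W_{1+iy}(t)\psi\|\le C_\varepsilon h^{-\frac{d-1}2-d}L^Ce^{t(p+\varepsilon)}.$$
The remainders have been absorbed by taking $m$ large, using (7) and $e^{tp}\ge h^{\kappa|p|}$.

By Weyl's law, $\Pi_h$ has rank $O(h^{-d})$. Expanding in an orthonormal eigenbasis therefore gives
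$$\|W_{1+iy}(t)\Pi_h\|\le C_\varepsilon h^{-2d+1/2}L^Ce^{t(p+\varepsilon)}.$$
With $\varepsilon=1/(4\kappa)$, this implies (12) for small $h$. ∎

## 6. Proof of Theorem A

Put
$$\omega(q)=\max_{\mu\in\mathcal M}\Big\{\int q\,d\mu-\big(\tfrac12\chi(\mu)-h_{KS}(\mu)\big)_+\Big\},$$
so that $\gamma(a)=-\omega(-a)$. The maximum is attained by upper semicontinuity. By Lemma 2, for $\theta>0$,
$$\theta\Pr(q/\theta-\varphi/2)=\max_{\mu\in\mathcal M}\Big\{\int q\,d\mu+\theta\big(h_{KS}(\mu)-\tfrac12\chi(\mu)\big)\Big\}.$$
The expression in braces is affine and upper semicontinuous in $\mu$, and affine in $\theta\in[0,1]$. Its maximum over $\mu$ is continuous in $\theta$. Sion's minimax theorem gives
$$\omega(q)=\inf_{0<\theta\le1}\theta\Pr(q/\theta-\varphi/2).\tag{14}$$

The next statement also covers pseudodifferential damping.

**Proposition 5.** *Assume (J), and fix $\varepsilon,C_1>0$. Let $T=P+ih(1+iy)Q$ with $y\in[-1,1]$. If $|\zeta-\frac12|\le C_1h$, $\operatorname{Im}\zeta\ge h(\omega(q)+\varepsilon)$ and $h$ is small, then*
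$$\|(T-\zeta)^{-1}\|\le Ch^{-2d-2}.$$

*Proof.* Choose $\theta$ within $\varepsilon/2$ of attaining the infimum in (14), and let $\kappa=4(d+1)/\varepsilon$. Apply (10) to $Q/\theta$ at $z=\theta(1+iy)$. This gives
$$\|e^{-it(T-\zeta)/h}\Pi_h\|\le h^{-2d-1}e^{-\varepsilon t/2}\qquad(0\le t\le\kappa L).$$
As in [S1], we form an approximate inverse:
$$\mathcal G=\frac ih\int_0^{\kappa L}e^{-it(T-\zeta)/h}\Pi_h\,dt+(P-\zeta)^{-1}(I-\Pi_h).$$
The second term is defined by the spectral theorem and has norm $O(h^{-1/2})$. Hence $\|\mathcal G\|=O(h^{-2d-2})$, and
$$(T-\zeta)\mathcal G=I-e^{-i\kappa L(T-\zeta)/h}\Pi_h+ih(1+iy)Q(P-\zeta)^{-1}(I-\Pi_h).$$
The last two terms are $O(h)$ and $O(h^{1/2})$. So $T-\zeta$ has a right inverse of norm $O(h^{-2d-2})$. It is Fredholm of index zero from $H^2$ to $L^2$, hence invertible. ∎

*Proof of (i).* By the symmetry $\tau\mapsto-\bar\tau$, we may assume $\operatorname{Re}\tau>0$. Take
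$$h=1/\operatorname{Re}\tau,\qquad Q=-a,\qquad y=h\operatorname{Im}\tau,\qquad\zeta=(h\tau)^2/2 .$$
Then $\frac{h^2}2\mathcal P(\tau)=T-\zeta$ exactly, and $\operatorname{Im}\zeta=h\operatorname{Im}\tau$. Proposition 5 gives (i).

*Proof of (ii).* The minimum defining $\gamma(a)$ is attained, and both of its terms are nonnegative. So $\gamma(a)=0$ exactly when some $\mu\in\mathcal M$ has $\int a\,d\mu=0$ and $h_{KS}(\mu)\ge\frac12\chi(\mu)$. By invariance, $\int a\,d\mu=0$ is equivalent to $\mu(\mathcal N)=1$. Thus $\gamma(a)>0$ is equivalent to (P).

The passage to energy decay is standard. On $\mathcal H=(H^1/\mathbb C)\times L^2$ with the energy norm, the operator $\mathcal A(u,v)=(v,\Delta u-2av)$ generates a contraction semigroup and has compact resolvent. Its nonzero eigenvalues are the numbers $-i\tau$, with $\tau\neq0$ an eigenfrequency.

There is no eigenvalue on the imaginary axis. Indeed, if $\tau\ne0$ is real and $\mathcal P(\tau)u=0$, then $\int a|u|^2=0$. So $u$ is a Laplace eigenfunction vanishing on an open set, and $u=0$ by unique continuation. If $\mathcal A(u,v)=0$, then $v$ is constant and $\Delta u=2av$. Integrating gives $v=0$, so $u$ is constant.

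For $\lambda\neq0$, the equation $(\lambda-\mathcal A)(u,v)=(f_0,f_1)$ reduces to
$$\mathcal P(i\lambda)u=f_1+(\lambda+2a)f_0,\qquad v=\lambda u-f_0 .$$
Assume (P). By (i), elliptic regularity and discreteness of the spectrum, there is $c>0$ such that $(\lambda-\mathcal A)^{-1}$ is holomorphic and polynomially bounded on $-c\le\operatorname{Re}\lambda\le1$. This proves the spectral gap.

For a large integer $k$, shift the contour in
$$e^{t\mathcal A}(2-\mathcal A)^{-k}=\frac1{2\pi i}\int_{\operatorname{Re}\lambda=1}e^{t\lambda}(2-\lambda)^{-k}(\lambda-\mathcal A)^{-1}d\lambda$$
to $\operatorname{Re}\lambda=-c$. It follows that the solution map $H^{1+s}\times H^s\to\mathcal H$ has norm $O(e^{-ct})$ for $s\ge k$. It is uniformly bounded for $s=0$. Interpolation gives $O(e^{-cst/k})$ for $0<s<k$. ∎

## 7. Proof of Theorem B

It is standard that $\mu\in\mathcal M$ [Z, Ch. 5]. The quasimode hypothesis gives $\|(I-\Pi_h)u_h\|\to0$. We may therefore replace $u_h$ by $\Pi_hu_h/\|\Pi_hu_h\|$, which preserves the hypothesis and the measure.

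For fixed $\kappa$, uniformly in $0\le s\le\kappa L$,
$$\|e^{-is(P-1/2)/h}u_h-u_h\|\le\frac sh\,\|(P-\tfrac12)u_h\|=o(1).$$
Take a real $q\in C_c^\infty(T^*M)$. Divide (11) by $t=\kappa L$ and let $h\to0$:
$$\int q\,d\mu\le\Pr(q-\varphi/2)+\frac{2d+1}\kappa .$$
Now let $\kappa\to\infty$. Both sides are continuous in the uniform norm, so
$$\int q\,d\mu\le\Pr(q-\varphi/2)\quad\text{for all real }q\in C^0(S^*M).$$
Choose $q=f+\varphi/2$, which compensates each orbit for its own unstable Jacobian. By Lemma 2,
$$\Pr(f)-\int f\,d\mu\ge\tfrac12\chi(\mu)\quad\text{for every continuous }f.$$
The theorem follows from (4). ∎

## 8. Proof of Theorem C

We apply Proposition 4 to plane waves, with a Hamiltonian that generates translation by $e^{tY}$. The facts used about invariant operators and spherical functions are in [H, Chs. II–IV].

Choose the positive roots so that $\alpha(Y)\le0$ for each of them. Let $\varrho$ be their half-sum, with multiplicities. Then
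$$\chi_Y:=\sum_\alpha m_\alpha\alpha(Y)_+=-2\varrho(Y).$$
Let $G=NAK$ be the corresponding Iwasawa decomposition, and let $X=G/K$. Define $H:X\to\mathfrak a$ by $H(na\cdot o)=\log a$ for $n\in N$, $a\in A$. The plane wave $e_\nu=e^{(i\nu+\varrho)\circ H}$ is a joint eigenfunction with parameter $\nu$. The spherical function is $\phi_\nu(x)=\int_Ke_\nu(kx)\,dk$.

Let $\psi$ be an eigenfunction of our sequence, with parameter $\nu$, and put $\lambda=h\nu$.

**The Hamiltonian.** Let $p_i$ be real homogeneous basic invariants of the Weyl group on $\mathfrak a^*$, of degrees $d_i$. The Harish-Chandra isomorphism gives formally self-adjoint invariant operators $\mathcal D_i$ of order $d_i$, acting by $p_i(\nu)$ on eigenfunctions with parameter $\nu$. The principal symbol of $\mathcal D_i$ is the $G$-invariant extension of $p_i$ to $T^*X$.

At a regular point the differentials $dp_i$ form a basis of $\mathfrak a$. Since $\lambda\to\Lambda$, we can write $Y=\sum c_i\,dp_i(\lambda)$ with bounded real coefficients $c_i=c_i(h)$. Set
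$$P=\sum c_ih^{d_i}\mathcal D_i,\qquad p=\sum c_ip_i,\qquad E=p(\lambda).$$
The operator $P$ is diagonal in an orthonormal basis of joint eigenfunctions on $M$, so it is essentially self-adjoint. It satisfies $P\psi=E\psi$ and $Pe_\nu=Ee_\nu$.

**Verification of (W1)–(W3).** Take $\Omega=X$, $S=\lambda\circ H$ and $V=\partial_\xi p(x,dS)$. Both $dS$ and $V$ are $NA$-invariant, which gives (W2).

At $o$ we have $dS=\lambda$. The gradient of the $K$-invariant polynomial $p$ at the regular point $\lambda$ is normal to its $K$-orbit, so it lies in $\mathfrak a$. Hence $V(o)=Y$, and
$$F_t(na\cdot o)=nae^{tY}\cdot o .$$
In a left-invariant frame of $NA$, $dF_t$ equals $\operatorname{Ad}(e^{-tY})$. It is the identity on $\mathfrak a$ and multiplies each positive root space by $e^{-t\alpha(Y)}\ge1$. This gives (W1), and also $\operatorname{div}V=\chi_Y$.

Since $p(x,dS)=E$, expansion in powers of $h$ gives
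$$e^{-iS/h}(P-E)e^{iS/h}=-ih(V+c')+h^2D.$$
Here $c'$ is constant in $x$, and $D$ is $NA$-invariant with bounded coefficients. The left side annihilates $e^{\varrho\circ H}$. Therefore $c'=-\varrho(Y)+O(h)=\frac12\operatorname{div}V+O(h)$. Absorbing the last error into $D$ gives (W3).

Since $P$ is $G$-invariant, (W1)–(W3) hold with the same constants for every $G$-translate of these data.

**Decomposition into plane waves.** Let $\beta\ge0$ be smooth and $K$-invariant on $X$, with $\beta(o)=1$, supported in the closed ball $B$ of radius $\delta/3$ about $o$. We claim that
$$\int_G\psi(g\cdot o)\,(\beta e_\nu)(g^{-1}x)\,dg=c_\nu\psi(x),\qquad c_\nu=\int_G(\beta|\phi_\nu|^2)(g\cdot o)\,dg.\tag{15}$$
Averaging $g$ on the right over $K$ replaces $e_\nu$ by $\phi_\nu$. Write $x=g_0\cdot o$ and $g=g_0g_1^{-1}$, and average $g_1$ on the right over $K$. The claim then follows from the mean value identity
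$$\int_K\psi(g_0kg_1^{-1}\cdot o)\,dk=\psi(g_0\cdot o)\,\overline{\phi_\nu(g_1\cdot o)} .$$

Since $\phi_\nu(o)=1$ and $|\nabla\phi_\nu|\le C/h$ on $B$, we have $c_\nu\ge ch^d$. Folding (15) over $\Gamma$ gives
$$\psi=c_\nu^{-1}\int_{\Gamma\backslash G}\psi(g\cdot o)\,\pi_*\big[(e^{iS/h}b)\circ g^{-1}\big]\,dg,\qquad b=\beta e^{\varrho\circ H}.\tag{16}$$

**Conclusion.** Let $\Pr$ now denote pressure for right translation by $e^{tY}$ on $\Gamma\backslash G/Z$. Regard a real $q\in C_c^\infty(T^*M)$ as a function on that space through $g\mapsto g\cdot(o,\Lambda)$.

Apply Proposition 4 to each wave in (16). The covectors along its trajectories are $gnae^{sY}\cdot(o,\lambda)$. Replacing $\lambda$ by $\Lambda$ changes the exponent by $O(t|\lambda-\Lambda|)=o(L)$. The points $\Gamma gnaZ$ corresponding to $\Sigma$ are $(t,\delta)$-separated, for a metric dominating the distance on $M$.

Thus (3), with $\varepsilon$ small in terms of $\kappa$, gives
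$$\|W_{1+iy}(t)\psi\|\le h^{-2d-1}e^{t(\Pr(q)-\chi_Y/2)}\qquad(|y|\le R,\ t=\kappa L)$$
for fixed $\kappa,R$ and small $h$.

Apply (6) with $\eta=1/\kappa$ and $\Pi$ the projection onto $\psi$. Since $\psi$ is an eigenfunction of $P$,
$$\langle Q\psi,\psi\rangle\le\Pr(q)-\tfrac12\chi_Y+\frac{2d+2}\kappa .$$
Let $h\to0$ and then $\kappa\to\infty$. By density, $\Pr(q)-\int q\,d\mu\ge\frac12\chi_Y$ for all continuous $q$. Now (4) gives $h_{KS}(\mu,e^Y)\ge\frac12\chi_Y$. ∎
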